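\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ev}{\mathbf{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pop}{\operatorname{pop}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\SSum}{\textsf{SubsetSum}}

\title{Approximating the Depth of Shortcuts and Transitive-Closure Spanners within $n^{1/4-\eps}$ is NP-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

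\begin{document}
\maketitle

\begin{abstract}
Shortcuts and transitive-closure spanners (TC spanners) reduce the diameter of a directed graph without changing its reachability relation. An $(\alpha_D,\alpha_S)$-approximation algorithm receives a graph that has a solution with $s$ edges and diameter $d$, and must return one with at most $\alpha_S s$ edges and diameter at most $\alpha_D d$. Chalermsook, Jiang, Mukhopadhyay and Nanongkai ruled out $(n^\eps,n^\eps)$-approximation for some small unspecified $\eps>0$, assuming the Projection Games Conjecture.

We remove the conjecture and raise the exponent of $\alpha_D$ to $1/4$. For every $\eps>0$ there is $\delta>0$ such that $(n^{1/4-\eps},n^\delta)$-approximation is NP-hard for both problems, even on acyclic graphs with $n$ vertices, $m$ edges and $m^{1+\delta}\le s\le n^{1+\eps}$. The exponent $1/4$ is that of the best known existential lower bound for linear-size shortcuts. In terms of the diameter $D$ of the input, the hardness factor is $D^{1-\eps}$, which is optimal. We also obtain an explicit polynomial hardness factor for every budget $s\approx n^{1+\tau}$ with $0\le\tau<1$. The reduction is deterministic, starts from Subset Sum, and uses no PCP.
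\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed graph with $n$ vertices and $m$ edges. A \emph{shortcut} of $G$ is a set $H$ of new edges $(u,v)$ such that $u$ already reaches $v$ in $G$. Its \emph{depth} is the diameter of $(V,E\cup H)$, that is, the largest finite distance in this graph.

Once a small shortcut of low depth is known, breadth-first search solves reachability with little work in few rounds. Thorup~\cite{Tho92} conjectured that such shortcuts always exist, and Hesse~\cite{Hes03} showed that they do not. Chalermsook, Jiang, Mukhopadhyay and Nanongkai~\cite{CJMN25} asked whether one can at least find a good shortcut in those graphs that have one. We study the quantitative form of their question.
\begin{center}\itshape
If a graph has a shortcut of almost linear size and small depth,\\ what depth can a polynomial-time algorithm reach with almost the same size?
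\end{center}

\paragraph{Formalizing approximation.}
We use the model of~\cite{CJMN25}. The input is $(G,d,s)$, with the promise that $G$ has a shortcut of depth at most $d$ and size at most $s$. An \emph{$(\alpha_D,\alpha_S)$-approximation algorithm} returns a shortcut of depth at most $\alpha_Dd$ and size at most $\alpha_Ss$. We consider $s\ge n$ throughout.

\paragraph{Connection to TC spanners.}
A \emph{TC spanner} of $G$ is a graph on $V$ with the same reachability relation. Its approximation problem is defined in the same way, but all of its edges are paid for. Hardness for shortcuts carries over to TC spanners when $s\ge m$, so we need hard instances that are sparse compared with their budget.

\paragraph{Existing works (upper bounds).}
Kogan and Parter~\cite{KP22} efficiently construct a shortcut of size $\widetilde O(n)$ and depth $\widetilde O(n^{1/3})$ in every graph. This is an $(\widetilde O(n^{1/3}),\widetilde O(1))$-approximation that ignores the promise. Berman et al.~\cite{BBMRY13} give a $(1,\widetilde O(\sqrt n))$-approximation for TC spanners. Building on both, \cite{CJMN25} achieves $(n^{\gamma_D},n^{\gamma_S})$ whenever $3\gamma_D+2\gamma_S>1$.

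\paragraph{Existing works (lower bounds).}
Hardness for $\alpha_D=1$ was shown by Bhattacharyya et al.~\cite{BGJRW12} for TC spanners, and by Dinitz, Koranteng and Nazari~\cite{DKN25} for shortcuts and hopsets. The closest result to ours is the main theorem of~\cite{CJMN25}. Under the Projection Games Conjecture (PGC)~\cite{Mos15}, it excludes $(n^\eps,n^\eps)$-approximation of both problems for some small $\eps>0$, which depends on the constant in the conjecture.

On the existential side, Bodwin and Hoppenworth~\cite{BH23} constructed graphs in which every $O(n)$-size shortcut has depth $\widetilde\Omega(n^{1/4})$; see also~\cite{HP21,VXX24}. For size $O(m)$, Hoppenworth, Xu and Xu~\cite{HXX25} proved a bound of $\Omega(n^{2/9})$.

\paragraph{Our results.}
We show that graphs with excellent shortcuts cannot be told apart efficiently from graphs that are essentially as bad as those of~\cite{BH23}.

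\begin{theorem}[Lower bound; informal]\label{thm:intro}
For every $\eps>0$ there is $\delta>0$ such that $(n^{1/4-\eps},n^\delta)$-approximation of shortcuts, and of TC spanners, is NP-hard. This holds for acyclic graphs with $m^{1+\delta}\le s\le n^{1+\eps}$.
\end{theorem}

In particular, the main theorem of~\cite{CJMN25} holds under $\mathrm P\ne\mathrm{NP}$ alone. The formal statement, Theorem~\ref{thm:main}, covers every budget exponent between $1$ and $2$. The strength of the bound can be measured in two ways.
\begin{description}
\item[In terms of the input diameter.] The empty shortcut achieves $\alpha_D=\diam(G)$. We show that $\alpha_D=\diam(G)^{1-\eps}$ is NP-hard, even with polynomial slack in the size. This exponent is optimal.
\item[In terms of $n$.] The exponent cannot exceed $1/3$, by~\cite{KP22}. We do not close the gap between $1/4$ and $1/3$. However, the negative instances of any gap reduction with an exponent above $1/4$ would improve the existential bound of~\cite{BH23}.
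\end{description}
Our size exponent is small: $\delta=2^{-O(1/\eps)}$.

\paragraph{Related work.}
Polynomial inapproximability without PGC was recently obtained for lattice and coding problems; see Hair and Sahai~\cite{HS26} and their account of OpenAI's result for the closest vector problem. Their analysis, like ours, decodes a witness from lists of polynomial size. It relies on linear constraints between the lists, which are not available here, and we use none of these results. The earlier ideas that our construction does use are credited in Section~\ref{sec:overview}.

\section{Preliminaries}

\paragraph{Graph terminology.}
A pair $(u,v)$ is \emph{reachable} if there is a directed path from $u$ to $v$. The diameter $\diam(G)$ is the largest distance of a reachable pair, and $E^T$ is the set of reachable pairs of distinct vertices. We write $[a]=\{1,\dots,a\}$ and $[a)=\{0,\dots,a-1\}$. Unit vectors are denoted by $\ev_l$.

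\subsection{Shortcut and TC spanner}

\begin{definition}
A \emph{$(d,s)$-shortcut} is a set $H\subseteq E^T\setminus E$ with $|H|\le s$ and $\diam(V,E\cup H)\le d$. A \emph{$(d,s)$-TC spanner} is a set $H\subseteq E^T$ with $|H|\le s$ that joins every pair of $E^T$ by a path of at most $d$ edges. In $(\alpha_D,\alpha_S)$-\textsf{MinShC} we are given $(G,d,s)$ such that a $(d,s)$-shortcut exists, and must find an $(\alpha_Dd,\alpha_Ss)$-shortcut. The same problem for TC spanners is $(\alpha_D,\alpha_S)$-\textsf{MinTC}.
\end{definition}

If $H$ is a $(d,s)$-TC spanner, then $H\setminus E$ is a $(d,s)$-shortcut.

\subsection{Subset Sum}

An instance of \SSum{} consists of nonnegative integers $A_1,\dots,A_N,T$ in binary. It is \emph{positive} if $\sum_i x_iA_i=T$ for some $x\in\{0,1\}^N$, and \emph{negative} otherwise. The problem is NP-complete~\cite{Kar72}. By appending zeros we may assume that $T+\sum_iA_i<2^N$, and that $N$ is a sufficiently large power of $2^h$, for any fixed integer $h\ge1$.

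\subsection{Main Results}

For $0\le\tau<1$ define
\[
\gamma(\tau)=\max_{h=1,2,\dots}\ \frac{h-(h+2)\tau}{(h+1)^2}.
\]
This number is positive, and it equals $(1-3\tau)/4$ for $\tau\le1/11$.

\begin{theorem}[Lower bound]\label{thm:main}
For all constants $0\le\tau<1$ and $\eps>0$ there are $\delta>0$ and a deterministic polynomial-time algorithm that maps a \SSum{} instance to an acyclic graph $G$ and an integer $s$ with
\[
n^{1+\tau-\eps}\le s\le n^{1+\tau+\eps},\qquad s\ge(n+m)^{1+\delta},\qquad \diam(G)\le n^{\gamma(\tau)+\eps},
\]
such that the following holds.
\begin{itemize}
\item \textup{(Completeness.)} If the instance is positive, then $G$ has an $(n^\eps,s)$-TC spanner.
\item \textup{(Soundness.)} If the instance is negative, then $G$ has no $(n^{\gamma(\tau)-\eps},n^\delta s)$-shortcut.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $0\le\tau<1$ and $0<\eps<1$, and let $\alpha_D$ be either $n^{\gamma(\tau)-\eps}$ or $\diam(G)^{1-\eps}$. For some $\delta>0$, both $(\alpha_D,n^\delta)$-\textup{\textsf{MinShC}} and $(\alpha_D,n^\delta)$-\textup{\textsf{MinTC}} are NP-hard, even for $G$ and $s$ as in Theorem~\ref{thm:main} and $d\ge n^\delta$.
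\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\eps'=\eps\gamma(\tau)/4$, decrease $\delta$ so that $\delta\le\eps'$, and put $d=\lceil n^{\eps'}\rceil$. For large $n$ we have $\alpha_Dd\le n^{\gamma(\tau)-\eps'}$. On a positive instance the promise of either problem holds, and on a negative instance no valid output exists. Validity of an output can be checked in polynomial time.
\end{proof}

Theorem~\ref{thm:intro} is the case $\tau=0$.

\section{Overview of Techniques}\label{sec:overview}

We describe the case $\tau=0$ and ignore factors $n^{O(\eps)}$. As in~\cite{CJMN25}, we prove hardness of an intermediate problem and plant copies of it in a geometric graph with rigid paths. To reach the exponent $1/4$, we plant it at every length scale.

\paragraph{A polynomial gap without PCPs (Section~\ref{sec:list}).}
A \emph{test} picks two primes and follows the prefix sums of a claimed \SSum{} solution modulo both. This is fingerprinting by a one-way verifier with small memory, in the spirit of~\cite{Lip90,Con93}. At each stage the state of the test is a \emph{label} that shows one residue and masks the other. We must buy a list of labels for each stage so that most tests can run inside the lists. Only a few integers agree often with a short list, by a Johnson-type bound for Chinese remainder codes (cf.~\cite{GRS00}). A run is unlikely ever to leave these integers, and a random prime distinguishes all of them from $T$ unless one equals $T$.

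\paragraph{The same cost at every scale (Section~\ref{sec:graph}).}
A block of level $j$ is a series of $B$ copies of the list problem, in which each label is a block of level $j-1$. Buying a label means jumping over its block. With $J$ levels the length is about $D=B^J$. We give the edges weights $(x,y)$ in convex position and store the accumulated weight in the vertex, following~\cite{Hes03,HP21}. The endpoints of a critical path then force it to maximize $\theta x-y$ for one direction $\theta$. As in~\cite{BH23,VXX24}, paths with nearby directions overlap on long stretches: level $j$ sees only the first $j$ digits of $\theta$ in base $B$, and the last of these selects its test.

A path meets about $D/B^j$ blocks of level $j$, and each block sees about $B^j$ directions. So jumping costs the same at every level. A positive instance can afford all levels, and a negative instance can afford none. The ranges of $x$ and $y$ are about $D$ and $D^2$, which gives $n\approx D^4$.

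\paragraph{Three further ingredients.}
First, one edge for each visible direction would make $m$ exceed $s$. We use a \emph{selector} with polynomially fewer edges than optimal paths (Section~\ref{sec:selector}). It is a small relative of the parametric shortest path constructions of Carstensen~\cite{Car83} and Mulmuley and Shah~\cite{MS01}.

Second, a shortcut may buy different lists at different accumulated weights, and these weights are correlated with the test. Our analysis of the list problem looks at only two consecutive lists at a time. A Fourier argument therefore suffices to control the correlation.

Third, completeness concerns all reachable pairs. We add a \emph{highway} that joins every noncritical pair by a path of logarithmic length. Entering it costs one unit of $y$, so critical paths cannot use it.

\section{Lower Bounds}

Section~\ref{sec:list} treats the list problem. Sections~\ref{sec:selector} and~\ref{sec:graph} construct the graph, Sections~\ref{sec:complete} and~\ref{sec:sound} analyze it, and Section~\ref{sec:final} proves Theorem~\ref{thm:main}.

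\subsection{Warm up: A List Problem with a Polynomial Gap}\label{sec:list}

Let $w\ge4N$ be a power of two and let $Q=w^8$. Let $\cP$ be the set of the first $Q$ primes, all of which are below $Q^2$. The sets of \emph{tests} and \emph{labels} are
\[
\cC=\cP^2\times\Z_{Q^2}^2,\qquad U=(\cP\times\Z_{Q^2}^2)\sqcup\cC .
\]
Thus $|\cC|=Q^6$ and $|U|\le Q^7$. For a test $c=(p_0,p_1,z_0,z_1)$, a \emph{stage} $t\in[N]$ and an integer $g$, put
\[
\lambda_{c,t}(g)=\bigl(p_t,\ g\bmod p_t,\ (g\bmod p_{t+1})+z_t\bigr)\in U,
\]
where subscripts of $p$ and $z$ are read modulo $2$. For fixed $c$ and $t$, this label and the residues of $g$ modulo $p_0$ and $p_1$ determine each other.

\begin{definition}[Steps and runs]
Add stages $0$ and $N+1$, whose only label is $\bot$. The \emph{$c$-steps} out of stage $t$ are the following pairs.
\begin{itemize}
\item For $t=0$: $(\bot,\lambda_{c,1}(0))$, $(\bot,\lambda_{c,1}(A_1))$ and $(\bot,c)$.
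\item For $0<t<N$: $(\lambda_{c,t}(g),\lambda_{c,t+1}(g+xA_{t+1}))$ for $g\in\Z$ and $x\in\{0,1\}$, and also $(c,c)$.
\item For $t=N$: $(\lambda_{c,N}(T),\bot)$ and $(c,\bot)$.
\end{itemize}
A sequence $(u_1,\dots,u_N)$ is a \emph{$c$-run} if $(u_t,u_{t+1})$ is a $c$-step out of stage $t$ for $0\le t\le N$, where $u_0=u_{N+1}=\bot$.
\end{definition}

The constant sequence $(c,\dots,c)$ ensures that every test has a run. Every other $c$-run has the form $u_t=\lambda_{c,t}(g_t)$, where $g_t=\sum_{i\le t}x_iA_i$ for some $x\in\{0,1\}^N$, and $g_N\equiv T$ modulo $p_0$ and $p_1$.

\begin{lemma}\label{lem:listyes}
If the instance is positive, there are sets $S_1^*,\dots,S_N^*\subseteq U$, each of size $Q^3$, whose product contains a $c$-run for every test $c$.
\end{lemma}

\begin{proof}
Let $g_t$ be the prefix sums of a solution, and take $S_t^*=\{(p,g_t\bmod p,z):p\in\cP,\ z\in\Z_{Q^2}\}$.
\end{proof}

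For soundness we must allow the lists to depend weakly on the test.

\begin{definition}
A random tuple $(c,S_1,\dots,S_N)$ with $c\in\cC$ and $S_t\subseteq U$ is \emph{decoupled} if
\begin{equation}\label{eq:dec}
\Bigl|\Ex\bigl[(\one[c=c_0]-Q^{-6})\,\langle\alpha(S_t),\beta(S_{t+1})\rangle\bigr]\Bigr|\le Q^{-10}
\end{equation}
for every $t<N$, every $c_0\in\cC$, and all maps $\alpha,\beta$ from $2^U$ to the unit ball of a Euclidean space.
\end{definition}

\begin{lemma}\label{lem:listno}
If the instance is negative and $(c,S_1,\dots,S_N)$ is decoupled, then
\[
\Pr[S_1\times\dots\times S_N\text{ contains a $c$-run}]\le\frac{5N}{w}+\frac{1}{wQ^3}\sum_{t=1}^N\Ex|S_t| .
\]
\end{lemma}

\begin{proof}
Replace every list of size greater than $wQ^3$ by the empty set. This preserves~\eqref{eq:dec}, and by Markov's inequality the second term bounds the probability that some list changes. It remains to prove the bound $5N/w$ when all lists have size at most $wQ^3$.

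\emph{Popular sums.} For such a list $S$, let $\pop_S(g)=\Pr[(p,g\bmod p,z)\in S]$, with $p\in\cP$ and $z\in\Z_{Q^2}$ uniform. Every $F\subseteq[2^N)$ with $|F|\le2w^3$ satisfies
\begin{equation}\label{eq:johnson}
\sum_{g\in F}\pop_S(g)\le\frac{|S|}{Q^3}+\frac{|F|^2N}{Q}<2w .
\end{equation}
Indeed, for each $p$ pick one element of $F$ from every occupied residue class. On average over $p$, these elements contribute at most $|S|/Q^3$. The other elements are no more numerous than the pairs in $F$ that are congruent modulo $p$, and each pair is congruent for at most $N$ primes.

Let $F_t(S)$ be the set of subset sums $g$ of $A_1,\dots,A_t$ with $\pop_S(g)\ge w^{-2}$. By~\eqref{eq:johnson} it has no subset of size $2w^3$. So $|F_t(S)|<2w^3$, and~\eqref{eq:johnson} applies to $F_t(S)$ itself.

\emph{Bad events.} For $t<N$, let $\Phi_t(c,S,S')$ count the pairs $(g,x)\in F_t(S)\times\{0,1\}$ for which, with $g'=g+xA_{t+1}$,
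\[
\lambda_{c,t}(g)\in S,\qquad \lambda_{c,t+1}(g')\in S',\qquad g'\notin F_{t+1}(S').
\]
If the lists contain a $c$-run, then one of the following happens:
\begin{enumerate}
\item[(i)] $c\in S_1$, or $\lambda_{c,1}(g)\in S_1$ for some $g\in\{0,A_1\}\setminus F_1(S_1)$;
\item[(ii)] $\Phi_t(c,S_t,S_{t+1})\ge1$ for some $t<N$;
\item[(iii)] some $g\in F_N(S_N)$ is congruent to $T$ modulo $p_0$.
\end{enumerate}
To see this, note that if (i) and (ii) fail, then the run comes from prefix sums $g_t$, and $g_t\in F_t(S_t)$ for all $t$ by induction.

\emph{An independent test.} Suppose first that $c$ is uniform and independent of the lists. Event (i) has probability at most $w/Q^3+2/w^2\le3/w^2$. Since $T$ is not a subset sum, (iii) has probability at most $2w^3N/Q\le1/w^2$. For fixed $g,g'$, the masks $z_0,z_1$ make the labels $\lambda_{c,t}(g)$ and $\lambda_{c,t+1}(g')$ independent, each distributed as in the definition of $\pop$. So~\eqref{eq:johnson} gives $\Ex\,\Phi_t\le2w\cdot2\cdot w^{-2}=4/w$.

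\emph{A decoupled test.} Suppose that, for each fixed $c$, a function $\Phi(c,S,S')$ can be written as $\sum_i\langle\alpha_i(S),\beta_i(S')\rangle$ with $\sum_i\sup\|\alpha_i\|\sup\|\beta_i\|\le Q^3$. Summing~\eqref{eq:dec} over $c_0$ shows that $\Ex\,\Phi(c,S_t,S_{t+1})$ is within $Q^6Q^3Q^{-10}=1/Q$ of its value for an independent uniform test. The indicators of (i) and (iii) have this form, because each depends on one list. For $\Phi_t$, let
\begin{align*}
D_x(S)&=\{g+xA_{t+1}:g\in F_t(S),\ \lambda_{c,t}(g)\in S\},\\
D'(S')&=\{g'\in F_{t+1}(S'):\lambda_{c,t+1}(g')\in S'\}.
\end{align*}
Then
\[
\Phi_t(c,S,S')=\sum_{x\in\{0,1\}}\Bigl(\Bigl\langle\sum_{g'\in D_x(S)}\ev_{\lambda_{c,t+1}(g')},\ \one_{S'}\Bigr\rangle-\bigl\langle\one_{D_x(S)},\one_{D'(S')}\bigr\rangle\Bigr),
\]
and the products of norms add up to at most $2(2w^3\sqrt{wQ^3}+2w^3)\le Q^3$. Hence the total probability of (i)--(iii) is at most $4/w^2+4(N-1)/w+(N+1)/Q\le5N/w$.
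\end{proof}

\subsection{Directions and Selectors}\label{sec:selector}

\paragraph{Parameters.}
Fix integers $h\ge1$, $J\ge2$ and $k\ge16h$. Until Section~\ref{sec:final}, constants in $O(\cdot)$ may depend on them, and $N$ is sufficiently large. Put $R_J=1$ and, for $j=J,\dots,1$,
\[
w_j=N^{J+2}R_j,\qquad Q_j=w_j^8,\qquad R_{j-1}=Q_j^7R_j .
\]
Level $j$ uses the list problem with $w=w_j$, whose tests and labels we call $\cC_j$ and $U_j$. Note that $\prod_{i>j}|U_i|\le R_j$. Next put
\[
M=Q_1^{21},\qquad B=M^h,\qquad K=B^4,\qquad \sigma=B^{J+k},
\]
\begin{equation}\label{eq:kappa}
\kappa_j=\frac{\sigma}{(BN)^{J-j}\,Q_{j+1}^3R_{j+1}}\quad(1\le j<J),\qquad\kappa_J=B\sigma .
\end{equation}
All these numbers are powers of $N$ with constant exponents. Since $N^{J-j}Q_{j+1}^3R_{j+1}\le w_j\le B$, we have
\begin{equation}\label{eq:kbounds}
B^{k+j-1}\le\kappa_j\le B^{k+j+1},
\end{equation}
and~\eqref{eq:kappa} also gives $\kappa_{j+1}\ge B\kappa_j$. Hence the numbers $P_j=\kappa_j^{1/h}$ are powers of two, $P_j\ge K^4$, and $M$ divides $P_{j+1}/P_j$. Let $P=4P_J$ and $b_j=P/P_j$. Finally, let
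\[
\nu_j=(BN)^{J-j}B(N+1),\qquad X_j=6K^3P_j,\qquad X=\sum_{j=1}^J\nu_jX_j,\qquad Y=hPX .
\]
The set of \emph{positions} is the box $\Omega=[2X)^h\times[2Y)$. We write $\T$ for the same set viewed as the group $\Z_{2X}^h\times\Z_{2Y}$.

\paragraph{Directions.}
A \emph{direction} is a vector $\theta\in[P)^h$. Its \emph{$j$-class} is $a_j(\theta)=\lfloor\theta/b_j\rfloor\in[P_j)^h$. There are $\kappa_j$ such classes, and the $j$-class determines the classes of all lower levels. An integer in $[P)$ is \emph{$j$-safe} if its distance from each of $b_j,2b_j,\dots,(P_j-1)b_j$ is at least $b_j/4$. A direction is \emph{safe} if all its coordinates are $j$-safe for all $j$.

An integer is $j$-safe whenever the two leading bits of its residue modulo $b_j$, written with $\log_2b_j$ bits, differ. These pairs of bit positions are disjoint for different $j$. So a uniform direction is safe with probability at least $2^{-hJ}$.

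A \emph{weight} is a vector $(x,y)\in\Z_{\ge0}^h\times\Z_{\ge0}$, and its \emph{gain} at $\theta$ is $\langle\theta,x\rangle-y$. Weights add along walks.

\paragraph{Selectors.}
Let $\pi_l(i,\beta)=(2i\,\ev_l,\ \beta i(i+1))$. The basic fact about these weights is that
\begin{equation}\label{eq:inc}
\text{passing from $\pi_l(i-1,\beta)$ to $\pi_l(i,\beta)$ changes the gain by }2(\theta_l-i\beta).
\end{equation}
We write a $j$-class as $a=(a^1,\dots,a^h)$ and split its first coordinate into digits:
\[
a^1=pK^3+qK^2+rK+e,\qquad p\in[P_j/K^3),\quad q,r,e\in[K).
\]
The selector saves edges by forgetting $p$ and later choosing it again.

\begin{definition}[Selector]
Let $b=b_j$. The \emph{selector of level $j$} is a multigraph with a source, a sink, and inner vertices $(1,q,e)$ and $(2,r,e)$ for $q,r,e\in[K)$. Its edges are:
\begin{enumerate}
\item from the source to $(1,q,e)$, one for each $p\in[P_j/K^3)$ and $a^2,\dots,a^h\in[P_j)$, of weight
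\[
\pi_1(pK^3+qK^2+e,\,b)+K^6\pi_1(p,bK^3)+\sum_{l\ge2}\pi_l(a^l,b);
\]
\item from $(1,q,e)$ to $(2,r,e)$, of weight $\bigl(2rK\ev_1,\ brK(2qK^2+2e+rK+1)\bigr)$;
\item from $(2,r,e)$ to the sink, one for each $p'\in[P_j/K^3)$, of weight $K^6\pi_1(p',bK^3)+(0,2bK^4p'r)$.
\end{enumerate}
\end{definition}

The selector has $\kappa_j/K+K^3+P_j/K\le3\kappa_j/K$ edges. Its source--sink paths correspond bijectively to pairs $(a,p')$. Expanding $a^1(a^1+1)$ shows that the path $(a,p')$ has weight
\begin{equation}\label{eq:weight}
\sum_{l=1}^h\pi_l(a^l,b)+K^6\pi_1(p,bK^3)+K^6\pi_1(p',bK^3)+\bigl(0,\ 2bK^4r(p'-p)\bigr).
\end{equation}
Each $x$-coordinate of this weight is at most $X_j$. The path with $p'=p$ is the \emph{canonical path of $a$}, and we denote its weight by $f_j(a)$.

\begin{lemma}\label{lem:selector}
One can compute convex functions $\psi_{j,l}:[P)\to\Z$ for $l\in[h]$, with $\psi_{j,l}(0)=0$ and increments in $[0,X_j]$, such that the following holds for $\psi_j(\theta)=\sum_l\psi_{j,l}(\theta_l)$. Every source--sink path of the selector has gain at most $\psi_j(\theta)$ at $\theta$. Equality holds if and only if all coordinates of $\theta$ are $j$-safe and the path is the canonical path of $a_j(\theta)$.
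\end{lemma}

\begin{proof}
The gain of~\eqref{eq:weight} is a sum of $h$ terms. Term $l$ is an affine function of $z=\theta_l$ that depends only on the choice $(a^1,p')$ if $l=1$, and only on the choice $a^l$ otherwise. We treat each term separately.

Let $z$ be $j$-safe, and put $i=\lfloor z/b\rfloor$ and $p^*=\lfloor i/K^3\rfloor$. All relevant changes in~\eqref{eq:inc} have absolute value at least $b/2$. So for $l\ge2$ the unique best choice is $a^l=i$. For $l=1$, the choice $(a^1,p')$ is worse than $(i,p^*)$ by at least
\[
\frac b2|a^1-i|+\frac{bK^6}{2}\bigl(|p-p^*|+|p'-p^*|\bigr)-2bK^5|p'-p| .
\]
As $K>4$, this is positive unless $(a^1,p')=(i,p^*)$. In both cases the canonical choice for $i$ is the unique maximizer. Call its affine function $g_i$, and set $\psi_{j,l}(z)=g_i(z)$.

The unsafe integers lie in the open intervals $(ib-b/4,\,ib+b/4)$ for $0<i<P_j$. There we define $\psi_{j,l}$ by linear interpolation between the two safe endpoints. The slopes of $g_0=0,g_1,g_2,\dots$ are increasing even integers in $[0,X_j]$, and $g_{i-1}(ib)=g_i(ib)$ by~\eqref{eq:inc}. So the interpolating slope is the mean of two consecutive slopes, and $\psi_{j,l}$ is integral and convex. Every choice is at most $\psi_{j,l}$ at both endpoints. It is strictly smaller at one of them, because their unique maximizers differ. Hence it is strictly smaller throughout the open interval.
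\end{proof}

We now assign a test to each class.

\begin{lemma}\label{lem:color}
For $2\le j\le J$ one can compute in deterministic polynomial time a map $\col_j:[M)\to\cC_j$ such that $c_j(a)=\col_j(a^1\bmod M)$ has the following property. For every $(j-1)$-class $a'$, every $c_0\in\cC_j$ and every character $\chi$ of $\T$,
\[
\Bigl|\Ex_a\bigl[(\one[c_j(a)=c_0]-Q_j^{-6})\,\chi(f_j(a))\bigr]\Bigr|\le Q_j^{-10},
\]
where $a$ is uniform among the $j$-classes that refine $a'$.
\end{lemma}

\begin{proof}
Since $M$ divides $P_j/P_{j-1}$, the residue $a^1\bmod M$ is uniform. So the expectation equals $M^{-1}\sum_{i\in[M)}(\one[\col_j(i)=c_0]-Q_j^{-6})v_i$ for fixed complex numbers with $|v_i|\le1$.

Let $\col_j$ be a random polynomial of degree below $2\mu$ over the field with $M$ elements, with values truncated to $\log_2|\cC_j|$ bits. The summands then have mean zero and are $2\mu$-wise independent. In the $2\mu$-th absolute moment, only products in which every index repeats survive, so this moment is $O_\mu(M^{-\mu})$. The absolute value therefore exceeds $Q_j^{-10}/2$ with probability $O_\mu((Q_j^{20}/M)^\mu)=O_\mu(N^{-\mu})$.

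There are $N^{O(1)}$ triples $(a',c_0,\chi)$, with an exponent independent of $\mu$. So for a large constant $\mu$, some polynomial achieves $Q_j^{-10}/2$ for all triples. Try all $M^{2\mu}$ polynomials, evaluate the absolute values to within $Q_j^{-10}/4$, and take one whose estimates are all at most $3Q_j^{-10}/4$.
\end{proof}

For $j=1$, let $\col_1$, and hence $c_1$, be any constant map to $\cC_1$.

\subsection{The Graph}\label{sec:graph}

\paragraph{Blocks.}
A \emph{block of level $0$} is a single vertex, which is both its source and its sink. For $j\ge1$, a \emph{round of level $j$} consists of the following.
\begin{enumerate}
\item For each $t\in[N]$ and $u\in U_j$, a separate block of level $j-1$, said to have stage $t$ and label $u$.
\item A new source and a new sink, which represent the label $\bot$ at stages $0$ and $N+1$.
\item For each $0\le t\le N$ and all labels $u$ at stage $t$ and $u'$ at stage $t+1$, a \emph{connector} from the sink of $u$ to the source of $u'$. It is a copy of the selector of level $j$, in which we keep an inner vertex with last entry $e$ exactly when $(u,u')$ is a $\col_j(e\bmod M)$-step out of stage $t$.
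\end{enumerate}
A \emph{block of level $j$} consists of $B$ rounds of level $j$ in series, the sink of each being the source of the next. Blocks of level $J$ are \emph{top blocks}.

Vertices other than inner vertices of connectors are \emph{main}. The main vertices of a top block lie in layers $0,\dots,L$, where $L=\sum_j\nu_j$. All connectors from layer $i-1$ to layer $i$ have the same level $\lev(i)$, and $\nu_j$ values of $i$ have $\lev(i)=j$.

A \emph{$\theta$-path} is a path between main vertices of a top block that, for every $j$, crosses each of its connectors of level $j$ along the canonical path of $a_j(\theta)$. Since $M$ divides $K$, this canonical path survives in a connector exactly when the two labels form a $c_j(a_j(\theta))$-step. Every test has a run, so induction on the level gives the following facts.
\begin{itemize}
\item Every block of level $j\ge1$ has a $\theta$-path from its source to its sink. All such paths have the same weight $W_j(a)$, which depends only on $a=a_j(\theta)$.
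\item The label sequences of the $\theta$-paths across a round of level $j$ are exactly the $c_j(a_j(\theta))$-runs.
\end{itemize}

\paragraph{The highway.}
For an integer interval $I=(i,i']\subseteq(0,L]$, put
\[
X_I=\sum_{t\in I}X_{\lev(t)},\qquad\Psi_{I,l}=\sum_{t\in I}\psi_{\lev(t),l},\qquad\varphi_{I,l}(\xi)=\max_{z\in[P)}\bigl(z\xi-\Psi_{I,l}(z)\bigr)\ge0 .
\]
Let $\Psi_I(\theta)=\sum_l\Psi_{I,l}(\theta_l)$ and $\varphi_I(x)=\sum_l\varphi_{I,l}(x_l)$, so that $\varphi_I(x)=\max_\theta(\langle\theta,x\rangle-\Psi_I(\theta))$.

The \emph{base graph} consists of $Z=B^{17}$ disjoint top blocks, one \emph{hub} $\eta_i$ in each layer $i$, and the following.
\begin{enumerate}
\item Each main vertex in layer $i$ has an \emph{entry edge} to $\eta_i$ of weight $(0,1)$, and an \emph{exit edge} from $\eta_i$ of weight $(0,0)$.
\item Each hub has a loop of weight $(0,2^t)$ for every integer $t\ge0$ with $2^t<2Y$.
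\item Each dyadic interval $I=(i,i']\subseteq(0,L]$ has a \emph{lane} from $\eta_i$ to $\eta_{i'}$. This is a series of $h$ bundles of parallel edges, joined at new vertices. Bundle $l$ has an edge of weight $(\xi\ev_l,\varphi_{I,l}(\xi))$ for each integer $0\le\xi\le X_I$.
\end{enumerate}
Main vertices and hubs are called \emph{ports}. A walk never visits more than $h+1$ consecutive vertices that are not ports.

\begin{lemma}\label{lem:highway}
Consider a walk of weight $(x,y)$ from a port $u$ in layer $i$ to a port $v$ in layer $i'$, and let $I=(i,i']$.
\begin{enumerate}
\item[(a)] Its gain at any $\theta$ is at most $\Psi_I(\theta)$. If equality holds and $u$ is main, then it is a $\theta$-path.
\item[(b)] If $y<2Y$ and the walk is not a $\theta$-path for any $\theta$, then some walk from $u$ to $v$ has the same weight and $O(\log N)$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
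(a) A connector of level $j$ gains at most $\psi_j(\theta)$ by Lemma~\ref{lem:selector}. The lane of $I'$ gains at most $\Psi_{I'}(\theta)$ by the definition of $\varphi_{I'}$. Exit edges gain zero, and entry edges and loops have negative gain. Summing gives the bound. In case of equality no entry edge is used. If $u$ is main, the walk thus stays in a top block, and the equality case of Lemma~\ref{lem:selector} applies to each of its connectors.

(b) We have $0\le x_l\le X_I$ for all $l$. By (a), the integer $y-\varphi_I(x)$ is nonnegative, and it is positive if $u$ is main. So we can go from $u$ to $\eta_i$ with weight exactly $(0,y-\varphi_I(x))$, using an entry edge if necessary and $O(\log N)$ loops. It remains to go from $\eta_i$ to $\eta_{i'}$ with weight $(x,\varphi_I(x))$, and then to take an exit edge if $v$ is main.

Split $I$ into $O(\log N)$ dyadic intervals $I_t$, and fix $l$. Put $\Delta_t(z)=\Psi_{I_t,l}(z)-\Psi_{I_t,l}(z-1)$ for $0<z<P$, and put $\Delta_t(0)=0$ and $\Delta_t(P)=X_{I_t}$. Each $\Delta_t$ is integral and nondecreasing. Choose $z\in[P)$ with
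\[
\sum_t\Delta_t(z)\le x_l\le\sum_t\Delta_t(z+1),
\]
and integers $\xi_t\in[\Delta_t(z),\Delta_t(z+1)]$ with sum $x_l$. By convexity, this $z$ attains the maximum in every $\varphi_{I_t,l}(\xi_t)$ and in $\varphi_{I,l}(x_l)$. Hence $\sum_t\varphi_{I_t,l}(\xi_t)=\varphi_{I,l}(x_l)$. In bundle $l$ of the lane of $I_t$, take the edge $\xi_t$.
\end{proof}

\paragraph{Definition of $G$.}
The vertices of $G$ are the pairs $(v,\omega)$ with $v$ a base vertex and $\omega\in\Omega$. A base edge from $u$ to $v$ of weight $W$ gives an edge from $(u,\omega)$ to $(v,\omega+W)$ whenever both positions lie in $\Omega$. There is no wrap-around. The budget is
\[
s=JZ\sigma|\Omega| .
\]
Parallel base edges have distinct weights, so each path of $G$ projects to a unique base walk. Weights are nonnegative, so for $\omega,\omega'\in\Omega$ every base walk from $u$ to $v$ of weight $\omega'-\omega$ lifts to a path from $(u,\omega)$ to $(v,\omega')$. Every nonempty closed base walk uses an entry edge or a loop, so $G$ is acyclic. The construction takes time $N^{O(1)}$.

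\begin{lemma}\label{lem:size}
Let $\Lambda_0=((h+1)^2J+(h+2)k)/h$. Then $n+m=O(s/B)$, and
\[
B^{\Lambda_0}\le n\le B^{\Lambda_0+15h+43},\qquad B^{k-10}\le s/n\le B^{k+1},\qquad\diam(G)\le B^{J+2}.
\]
\end{lemma}

\begin{proof}
A top block has at most $\nu_jR_jQ_j^{14}\le B^{J-j+1}Q_j^{15}\le B^{J-j+2}$ connectors of level $j$. By~\eqref{eq:kbounds}, each has at most $3B^{k+j-3}$ edges. So a top block has $O(\sigma/B)$ edges, $O(B^{J+1})$ main vertices, and $O(B^{J+1}K^2)=O(B^{J+9})$ vertices in all.

From $\nu_1\ge B^J$, $\nu_j\le B^{J-j+2}$ and~\eqref{eq:kbounds} we get
\[
B^J\le L=O(B^{J+1}),\qquad B^{J+k/h}\le X=O(B^{J+k/h+15}).
\]
The hubs, lanes and loops have $O(L)$ vertices and $O(X\log N)=O(Z\sigma/B)$ edges. There are $O(ZB^{J+1})$ entry and exit edges. Thus the base graph has $O(Z\sigma/B)$ edges, and between $ZB^J$ and $O(ZB^{J+9})$ vertices. This gives the bounds on $n+m$ and $s/n$.

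We have $|\Omega|=2^{h+1}hX^{h+1}P$ and $P=4B^{(J+k+1)/h}$. The bounds on $n$ follow because $\Lambda_0=J+(h+1)(J+k/h)+(J+k)/h$. Finally, a $\theta$-path has at most $3L$ edges. Applying Lemma~\ref{lem:highway}(b) between the first and last port of a path gives $\diam(G)\le3L+O(\log N)$.
\end{proof}

\subsection{Completeness}\label{sec:complete}

\begin{lemma}\label{lem:yes}
If the instance is positive, then $G$ has a $(B^3,s)$-TC spanner.
\end{lemma}

\begin{proof}
Call a block of level $j<J$ and stage $t$ \emph{honest} if its label lies in the set $S_t^*$ given by Lemma~\ref{lem:listyes} for $w=w_{j+1}$. For every honest block $C$ of level $1\le j<J$, every $j$-class $a$, and every $\omega\in\Omega$ with $\omega+W_j(a)\in\Omega$, put into $H$ the reachable pair
\[
\bigl((\text{source of }C,\ \omega),\ (\text{sink of }C,\ \omega+W_j(a))\bigr).
\]
We do this regardless of the labels of the blocks that enclose $C$. A top block has at most $(BN)^{J-j}Q_{j+1}^3R_{j+1}=\sigma/\kappa_j$ honest blocks of level $j$. So $|H|\le(J-1)Z\sigma|\Omega|$, and $|E\cup H|\le s$ by Lemma~\ref{lem:size}.

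We now shorten lifted $\theta$-paths while keeping their endpoints. Suppose first that the path crosses a whole block of level $j\ge1$, honest or not. In each round, switch to a $c_j(a_j(\theta))$-run through honest blocks. This does not change the weight. Each honest block is a single vertex or is crossed by one edge of $H$. So $B(4N+3)$ edges suffice.

Let $d_j$ be the largest number of edges needed for a $\theta$-path inside a block of level $j$. Then $d_0=0$. Such a path consists of at most two $\theta$-paths inside blocks of level $j-1$, at most $BN$ complete crossings of such blocks, and at most $B(N+1)$ connectors of level $j$. Hence
\[
d_j\le2d_{j-1}+BN\cdot B(4N+3)+3B(N+1),
\]
and $d_J=O(B^2N^2)$.

Finally, take any path in $G$. Apart from $O(1)$ edges, it runs between two ports. By Lemma~\ref{lem:highway}(b), that part is a lifted $\theta$-path or can be replaced by $O(\log N)$ edges. So $E\cup H$ has diameter $O(B^2N^2)\le B^3$.
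\end{proof}

\subsection{Soundness}\label{sec:sound}

\begin{lemma}\label{lem:no}
If the instance is negative, then $G$ has no $(B^J/2,\,Ns)$-shortcut.
\end{lemma}

\begin{proof}
Let $H\subseteq E^T$ with $|H|\le Ns$. For each edge of $H$, fix a path of $G$ between its endpoints, called its \emph{expansion}.

\paragraph{Each edge marks at most one triple.}
The \emph{core} of an edge of $H$ is the part of its expansion between the first and last main vertex. Suppose that the core projects to a $\theta$-path for some $\theta$ and crosses at least one connector. Otherwise the edge marks nothing.

Let $C$ be the smallest block containing this projection, and let $j$ be its level. By minimality the core crosses a connector of level $j$, so it determines $a=a_j(\theta)$. Let the source of $C$ lie in layer $i$, and let the core start in layer $i'$ at position $\omega'$. Put
\[
\omega=\omega'-\sum_{t\in(i,i']}f_{\lev(t)}\bigl(a_{\lev(t)}(\theta)\bigr)\in\T .
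\]
All levels in this sum are at most $j$, so it depends on $\theta$ only through $a$. The edge \emph{marks} the triple $(C,a,\omega)$.

Fix a top block that contains at most $|H|/Z\le NJ\sigma|\Omega|$ marked triples. We work in this top block from now on.

\paragraph{A random critical pair.}
Choose $\theta\in[P)^h$ and $\omega_0\in\T$ uniformly and independently, and put
\[
\omega_i=\omega_0+\sum_{t\in(0,i]}f_{\lev(t)}\bigl(a_{\lev(t)}(\theta)\bigr)\in\T .
\]
Each $\omega_i$ is uniform and independent of $\theta$. A block $C$ of level $j\ge1$ with source in layer $i$ is \emph{hit} if $(C,a_j(\theta),\omega_i)$ is marked. A marked triple of level $j$ causes a hit with probability $1/(\kappa_j|\Omega|)$. Hence
\begin{equation}\label{eq:hit}
\Ex[\text{number of hit blocks of level }j]\le NJ\sigma/\kappa_j .
\end{equation}
In particular, the top block is hit with probability at most $NJ/B=o(1)$.

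\paragraph{The lists.}
The \emph{address} of a round of level $j$ is the sequence $(\rho_J,t_J,\dots,\rho_{j+1},t_{j+1},\rho_j)$ of round numbers and stages that leads to it from the top block. It omits the labels of the enclosing blocks. There are $B(BN)^{J-j}$ addresses of level $j$, and rounds with the same address occupy the same layers.

Fix an address of level $j\ge2$. Let $S_t\subseteq U_j$ be the set of labels $u$ such that, in some round with this address, the block with stage $t$ and label $u$ is hit. Let $c=c_j(a_j(\theta))$. Call the address \emph{open} if $S_1\times\dots\times S_N$ contains a $c$-run.

We claim that $(c,S_1,\dots,S_N)$ is decoupled. Fix $t<N$, let $i$ be the layer of the sources at stage $t$, and condition on $a'=a_{j-1}(\theta)$. Then $a=a_j(\theta)$ is uniform among the refinements of $a'$, and $\omega_i$ is uniform and independent of $a$. The list $S_t$ is a function of $\omega_i$, and $S_{t+1}$ is a function of $\omega_i+W_{j-1}(a')+f_j(a)$. So the conditional expectation in~\eqref{eq:dec} has the form
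\[
\Ex_{a,\omega}\bigl[\zeta(a)\,\langle\alpha'(\omega),\beta'(\omega+f_j(a))\rangle\bigr]=\sum_\chi\Ex_a\bigl[\zeta(a)\chi(f_j(a))\bigr]\,\bigl\langle\widehat{\alpha'}(\chi),\widehat{\beta'}(\chi)\bigr\rangle .
\]
Here $\zeta(a)=\one[c_j(a)=c_0]-Q_j^{-6}$, the maps $\alpha',\beta'$ send $\T$ to the unit ball, and hats denote Fourier coefficients. By Cauchy--Schwarz and Parseval, $\sum_\chi\|\widehat{\alpha'}(\chi)\|\,\|\widehat{\beta'}(\chi)\|\le1$. So Lemma~\ref{lem:color} bounds the absolute value by $Q_j^{-10}$. Averaging over $a'$ proves the claim.

By~\eqref{eq:hit} and~\eqref{eq:kappa}, the average of $\sum_t\Ex|S_t|$ over the addresses of level $j$ is at most
\[
\frac{NJ\sigma/\kappa_{j-1}}{B(BN)^{J-j}}=JN^2Q_j^3R_j .
\]
By Lemma~\ref{lem:listno}, the expected fraction of open addresses of level $j$ is therefore at most
\[
\frac{5N+JN^2R_j}{w_j}=O(N^{-J}).
\]

\paragraph{Fixing the pair.}
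Call $\rho=(\rho_J,\dots,\rho_1)\in[B]^J$ \emph{good} if no open address has round numbers that agree with $\rho$. Each $\rho$ agrees with $N^{J-j}$ addresses of level $j$, and all addresses of level $j$ agree with equally many tuples. So the expected fraction of tuples that are not good is at most $\sum_{j\ge2}N^{J-j}\cdot O(N^{-J})=O(N^{-2})$.

Thus, with probability $1-o(1)$, the top block is not hit and at least half of the tuples are good. With probability at least $2^{-hJ-h-1}$, the direction $\theta$ is safe and $\omega_0\in[X)^h\times[Y)$. Fix an outcome with all four properties.

Let $(x,y)$ be the weight of a $\theta$-path across the top block. Since $\theta$ is safe, its gain is $\Psi_{(0,L]}(\theta)\ge0$. So $x_l\le X$ for all $l$, and $y\le\langle\theta,x\rangle\le Y$. It follows that the sums defining the $\omega_i$ do not wrap around, and that $(\text{source},\omega_0)$ reaches $(\text{sink},\omega_L)$ in $G$.

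\paragraph{Every path between the pair is long.}
Let $\Pi$ be a path between these two vertices in $E\cup H$. Replacing its edges from $H$ by their expansions gives a path $\Pi^*$ in $G$. The projection of $\Pi^*$ has weight $(x,y)$, so it is a $\theta$-path by Lemma~\ref{lem:highway}(a). In particular, $\Pi^*$ is at position $\omega_i$ in layer $i$.

For a good tuple $\rho$, we find nested blocks $C_J\supset\dots\supset C_1$ that are crossed by $\Pi^*$ and are not hit. Start with the top block $C_J$. Given $C_j$ with $j\ge2$, consider its round number $\rho_j$. The address of this round is not open, and $\Pi^*$ follows a $c_j(a_j(\theta))$-run through it. So some block of this run is not hit, and we call it $C_{j-1}$.

Now consider the first connector that $\Pi^*$ crosses in round $\rho_1$ of $C_1$. Suppose that all three edges of this crossing lie in the expansion of one edge of $\Pi$. The core of that edge is a subpath of $\Pi^*$ containing the crossing, so the smallest block containing it is some $C_j$. The edge then marks $(C_j,a_j(\theta),\omega_i)$, where $i$ is the layer of the source of $C_j$. So $C_j$ is hit, a contradiction.

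Hence $\Pi$ itself visits an inner vertex of this connector. Different good tuples give different connectors. So $\Pi$ has at least $B^J/2$ vertices besides its endpoints, and its length exceeds $B^J/2$.
\end{proof}

\subsection{Choosing the Constants}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h$ attain the maximum defining $\gamma=\gamma(\tau)$, so that $(h+1)^2\gamma+(h+2)\tau=h$. For a large constant $\Lambda$, run the construction with
\[
J=\lceil\gamma\Lambda\rceil+1,\qquad k=\lceil\tau\Lambda\rceil+16h .
\]
In this proof, constants in $O(\cdot)$ depend only on $h$. Lemma~\ref{lem:size} gives $\log_Bn=\Lambda+O(1)$, and therefore
\[
s=n^{1+\tau\pm O(1/\Lambda)},\quad \diam(G)\le n^{\gamma+O(1/\Lambda)},\quad B^3=n^{O(1/\Lambda)},\quad B^J/2\ge n^{\gamma-O(1/\Lambda)} .
\]
Choose $\Lambda=O(1/\eps)$ so that all error terms are at most $\eps$.

Since $w_{j-1}=w_j^{57}$, we have $\log_NB=168h(J+2)57^{J-1}$. So $n^{2\delta}\le N$ for some constant $\delta=2^{-O(1/\eps)}$. For large $N$, Lemma~\ref{lem:size} gives $s\ge N(n+m)\ge(n+m)^{1+\delta}$, using $n+m\le n^2$. Completeness follows from Lemma~\ref{lem:yes}, and soundness follows from Lemma~\ref{lem:no}.
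\end{proof}

\section{Open Problems}

Is there an $(n^{1/4+\eps},n^\delta)$-approximation for all constants $\eps,\delta>0$? This would make Theorem~\ref{thm:intro} tight in terms of $n$. Such an algorithm may use the promise, so it need not settle the worst-case depth of linear-size shortcuts.

Because our size exponent is small, we do not decide whether the $(n^{0.1},n^{0.1})$-approximation suggested in~\cite{CJMN25} exists. A first step would be to make $\delta$ polynomial in $\eps$.

\begin{thebibliography}{BBMRY13}
\small

\bibitem[BBMRY13]{BBMRY13}
P.~Berman, A.~Bhattacharyya, K.~Makarychev, S.~Raskhodnikova, and G.~Yaroslavtsev.
Approximation algorithms for spanner problems and directed Steiner forest.
\emph{Inf. Comput.}, 222:93--107, 2013.

\bibitem[BGJRW12]{BGJRW12}
A.~Bhattacharyya, E.~Grigorescu, K.~Jung, S.~Raskhodnikova, and D.~P. Woodruff.
Transitive-closure spanners.
\emph{SIAM J. Comput.}, 41(6):1380--1425, 2012.

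\bibitem[BH23]{BH23}
G.~Bodwin and G.~Hoppenworth.
Folklore sampling is optimal for exact hopsets: Confirming the $\sqrt n$ barrier.
In \emph{FOCS}, pages 701--720, 2023.

\bibitem[Car83]{Car83}
P.~J. Carstensen.
\emph{The Complexity of Some Problems in Parametric Linear and Combinatorial Programming}.
PhD thesis, University of Michigan, 1983.

\bibitem[CJMN25]{CJMN25}
P.~Chalermsook, Y.~Jiang, S.~Mukhopadhyay, and D.~Nanongkai.
Shortcuts and transitive-closure spanners approximation.
arXiv:2502.08032, 2025.

\bibitem[Con93]{Con93}
A.~Condon.
The complexity of the max word problem and the power of one-way interactive proof systems.
\emph{Comput. Complexity}, 3:292--305, 1993.

\bibitem[DKN25]{DKN25}
M.~Dinitz, A.~Koranteng, and Y.~Nazari.
Approximation algorithms for optimal hopsets.
In \emph{ICALP}, pages 69:1--69:20, 2025.

\bibitem[GRS00]{GRS00}
O.~Goldreich, D.~Ron, and M.~Sudan.
Chinese remaindering with errors.
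\emph{IEEE Trans. Inf. Theory}, 46(4):1330--1338, 2000.

\bibitem[Hes03]{Hes03}
W.~Hesse.
Directed graphs requiring large numbers of shortcuts.
In \emph{SODA}, pages 665--669, 2003.

\bibitem[HP21]{HP21}
S.-E. Huang and S.~Pettie.
Lower bounds on sparse spanners, emulators, and diameter-reducing shortcuts.
\emph{SIAM J. Discrete Math.}, 35(3):2129--2144, 2021.

\bibitem[HS26]{HS26}
I.~M. Hair and A.~Sahai.
Resolving the hardness of approximation factor for the Euclidean shortest vector problem and more.
arXiv:2612.12869, 2026.

\bibitem[HXX25]{HXX25}
G.~Hoppenworth, Y.~Xu, and Z.~Xu.
New separations and reductions for directed hopsets and preservers.
In \emph{SODA}, pages 4405--4443, 2025.

\bibitem[Kar72]{Kar72}
R.~M. Karp.
Reducibility among combinatorial problems.
In \emph{Complexity of Computer Computations}, pages 85--103, 1972.

\bibitem[KP22]{KP22}
S.~Kogan and M.~Parter.
New diameter-reducing shortcuts and directed hopsets: Breaking the $\sqrt n$ barrier.
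In \emph{SODA}, pages 1326--1341, 2022.

\bibitem[Lip90]{Lip90}
R.~J. Lipton.
Efficient checking of computations.
In \emph{STACS}, pages 207--215, 1990.

\bibitem[Mos15]{Mos15}
D.~Moshkovitz.
The projection games conjecture and the NP-hardness of $\ln n$-approximating set-cover.
\emph{Theory Comput.}, 11:221--235, 2015.

\bibitem[MS01]{MS01}
K.~Mulmuley and P.~Shah.
A lower bound for the shortest path problem.
\emph{J. Comput. Syst. Sci.}, 63(2):253--267, 2001.

\bibitem[Tho92]{Tho92}
M.~Thorup.
On shortcutting digraphs.
In \emph{WG}, pages 205--211, 1992.

\bibitem[VXX24]{VXX24}
V.~Vassilevska Williams, Y.~Xu, and Z.~Xu.
Simpler and higher lower bounds for shortcut sets.
In \emph{SODA}, pages 2643--2656, 2024.

\end{thebibliography}

\end{document}
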